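\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Cat}{\mathscr{C}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\wt}{\widetilde}

\title{Formal group laws and $\ZZ_2$-indices of joins and products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P91, 55N22, Secondary 55M20, 05C15}

\begin{document}

\begin{abstract}
To each valuation $v$ of the complex cobordism ring of $\mathbb{R}P^\infty$ we attach a real invariant $h_v$ of finite free $\ZZ_2$-complexes. It is monotone under $\ZZ_2$-maps, is additive under joins, and satisfies Hedetniemi's equality for products. We show that there are no other normalized invariants with these properties. We also prove an asymptotic converse of the Borsuk--Ulam theorem: if $h_v(X)<h_v(Y)$ for every $v$, then the $k$-fold join of $X$ has a $\ZZ_2$-map to the $k$-fold join of $Y$ for all large $k$. This gives formulas for the asymptotic $\ZZ_2$-index of a complex and of a product. As an application, the infimum of the asymptotic indices of products of two complexes of asymptotic index at least $n$ is $2\log_2 n+O(1)$.
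\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it $\ZZ_2$-complex} is a finite free $\ZZ_2$-CW-complex, and the relation $X\to Y$ means that a $\ZZ_2$-map from $X$ to $Y$ exists. The {\it $\ZZ_2$-index} $\ind(X)$ is the least $n$ such that $X\to S^n$, where spheres carry the antipodal involution. Lower bounds for it come from cohomology theories (see \cite{CF} and \cite{Stolz}). They enter graph theory through the inequality $\chi(G)\ge \ind(B(G))+2$, where $B(G)$ is the box complex of a simple graph $G$. Our aim is to find all such bounds that behave well under joins and products, and to show that together they govern the existence of $\ZZ_2$-maps between large joins.

Hedetniemi conjectured that $\chi(G\times H)=\min\{\chi(G),\chi(H)\}$ (see \cite{Zhu} for a survey). Matsushita \cite{Matsushita} and Wrochna \cite{Wrochna} showed that this would imply
\begin{equation}\label{eq:top}
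\ind(X\times Y)=\min\{\ind(X),\ind(Y)\}.
\end{equation}
The conjecture on graphs was refuted by Shitov \cite{Shitov}. A recent preprint of Raanes \cite{Raanes} gives counterexamples even to its weak form, which asks that $\chi(G\times H)$ tend to infinity with $\min\{\chi(G),\chi(H)\}$. For finite groups other than cyclic $p$-groups and generalized quaternion groups, the analogue of \eqref{eq:top} and its weak form both fail \cite{BD, Daneshpajouh}. On the positive side, Daneshpajouh, Karasev, and Volovikov \cite{DKV} proved \eqref{eq:top} with the index replaced by the height of the first Stiefel--Whitney class $w_1$ of the covering $X\to X/\ZZ_2$. This leads to two questions. Which other lower bounds survive products, and how much of the index do they see?

We write $X*Y$ for the join, and $X^{*k}$ for the join of $k$ copies of $X$.

\begin{dfn}
A {\it Hedetniemi index} is a real-valued function $h$ on $\ZZ_2$-complexes such that
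\begin{enumerate}
\item $X\to Y$ implies $h(X)\le h(Y)$,
\item $h(X*Y)=h(X)+h(Y)$ and $h(S^0)=1$,
\item $h(X\times Y)=\min\{h(X),h(Y)\}$.
\end{enumerate}
\end{dfn}

Such a function satisfies $h(S^{n-1})=n$, and hence $h(X)\le\ind(X)+1$. The least $n$ with $w_1^n=0$ is a Hedetniemi index, and we know of no other example in the literature.

Let $\LL$ be the Lazard ring and $[2](x)$ the $2$-series of the universal formal group law. Then $\LL[[x]]/([2](x))$ is the periodic complex cobordism ring of $\mathbb{R}P^\infty$. Let $\VV$ be the set of its {\it valuations}, by which we mean the functions $v$ from this ring to $[0,\infty]$ such that
$$v(ab)=v(a)+v(b),\quad v(a+b)\ge\min\{v(a),v(b)\},\quad v(0)=\infty,\quad v(x)=2.$$
An element of $\VV$ is thus given by a formal group law over a complete valuation ring together with a point of order two. We attach a function $h_v$ to every $v\in\VV$ (Definition \ref{dfn:hv}). Our first main result is the following classification.

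\begin{thm}\label{thm:class}
Every $h_v$ is a Hedetniemi index, and every Hedetniemi index is equal to $h_v$ for some $v\in\VV$.
\end{thm}

Each $h_v$ gives a theorem of Borsuk--Ulam type: if $h_v(X)>h_v(Y)$, then there is no $\ZZ_2$-map $X^{*k}\to Y^{*k}$ for any $k\ge1$. Our second main result says that asymptotically there are no other obstructions. It needs no assumption on dimension or connectivity.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be $\ZZ_2$-complexes.
\begin{enumerate}
\item Let $r_k$ be the least $r\ge0$ such that $X^{*k}\to Y^{*k}*S^{r-1}$. Then
$$\lim_{k\to\infty}\frac{r_k}{k}=\max_{v\in\VV}\,\max\{0,\,h_v(X)-h_v(Y)\}.$$
\item If $h_v(X)<h_v(Y)$ for every $v\in\VV$, then $X^{*k}\to Y^{*k}$ for all sufficiently large $k$.
\end{enumerate}
\end{thm}

Define the {\it asymptotic index} of $X$ by
$$\rho(X)=\lim_{k\to\infty}\frac{\ind(X^{*k})+1}{k}=\inf_{k\ge1}\frac{\ind(X^{*k})+1}{k}.$$
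Taking $Y$ to be empty in Theorem \ref{thm:main}, we obtain the following.

\begin{cor}\label{cor:rho}
For all $\ZZ_2$-complexes $X$ and $Y$ we have
$$\rho(X)=\max_{v\in\VV}h_v(X),\qquad \rho(X\times Y)=\max_{v\in\VV}\,\min\{h_v(X),h_v(Y)\}.$$
\end{cor}

So the asymptotic form of \eqref{eq:top} asks whether a maximum and a minimum can be exchanged. They cannot, but the weak form of the conjecture is true for $\rho$, and we determine its rate up to an additive constant.

\begin{thm}\label{thm:log}
For every integer $n\ge2$ we have
$$2\lceil\log_2 n\rceil-2\;\le\;\inf\{\rho(X\times Y)\mid \rho(X),\rho(Y)\ge n\}\;\le\;2\lceil\log_2 n\rceil.$$
\end{thm}

The box complex preserves products up to $\ZZ_2$-homotopy equivalence (see \cite{Matsushita}). Hence for graphs we get
$$\chi(G\times H)\ge1+\min\{h_v(B(G)),h_v(B(H))\}\qquad(v\in\VV).$$
In particular, $\chi(G\times H)\ge2\lceil\log_2n\rceil-1$ whenever both box complexes have asymptotic index at least $n$. Theorem \ref{thm:log} also implies that \eqref{eq:top} can fail (Remark \ref{rem:fail}).

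The proof of Theorem \ref{thm:main} has two steps. We first show that, for large joins, the existence of $\ZZ_2$-maps is decided by complex cobordism up to a sublinear error. This uses the Hopkins--Smith form of the nilpotence theorem. We then pass from complex cobordism to a valuation ring by repeatedly enlarging the coefficients. Both steps rest on the following fact (Lemma \ref{lem:key}): an obstruction that vanishes in some cohomology theory can be pushed into filtration $n$, on the $k$-fold join, by adding a sphere whose dimension does not depend on $k$.

\begin{rem}
Our existence results are asymptotic. They do not determine $\ind(X)$ for an individual complex, and we give no explicit bound for $k$ in Theorem \ref{thm:main}(2).
\end{rem}

We now record where our tools come from. The form of Theorem \ref{thm:main} is modelled on Strassen's asymptotic spectra \cite{Strassen}, which Zuiddam \cite{Zuiddam} applied to graphs. The function $h_v$ is a numerical version of the ideal-valued index of Fadell and Husseini \cite{FH}. Formal group laws were used in Borsuk--Ulam theorems by Munkholm and Nakaoka \cite{MN}, and $K$-theory by Stolz \cite{Stolz}, among others. The passage from joins to products is in the spirit of \cite{DKV}. Our use of thick subcategories follows the viewpoint of \cite{Mathew}. The construction of valuation rings imitates Chevalley's extension theorem and Tate's Laurent covers, and is analogous to the descent results of \cite{BS}.

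Section 2 fixes notation and reduces the problem to stable homotopy theory. Section 3 contains the reduction to complex cobordism. In Section 4 we obtain Hedetniemi indices from ring spectra, and in Section 5 we attach such ring spectra to valuations. Theorems \ref{thm:class} and \ref{thm:main} are proved in Section 6, and Theorem \ref{thm:log} in Section 7.

\section{Preliminaries}

\subsection{Joins and spectra}
We allow the empty complex $S^{-1}=\emptyset$. Let $\wt X$ be the one-point compactification of the open cone on $X$. The apex and the point at infinity form a subspace $S^0$ with trivial action, and we have a cofibre sequence
$$X_+\longrightarrow S^0\xrightarrow{\;i_X\;}\wt X.$$
There is a homeomorphism $\wt{X*Y}\cong\wt X\wedge\wt Y$ under $S^0$. For $X=S^{r-1}$ we get the representation sphere $\wt X=S^{r\sigma}$, where $\sigma$ is the sign representation, and we write $a^r$ for $i_X$.

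Let $\Cat$ be the $\infty$-category of functors from $B\ZZ_2$ to spectra, with unit $\Sph$. Equivalences in $\Cat$ are detected on underlying spectra. We omit $\Sigma^\infty$, give ordinary spectra the trivial action, and write $E^h$ for the homotopy fixed points of $E\in\Cat$. Since $X$ is finite and free, $F(X_+,E)^h$ is a finite limit of copies of the underlying spectrum of $E$. It therefore commutes with colimits in $E$ and with smashing with an ordinary spectrum.

Let $W\in\Cat$. A map $f$ in $\Cat$ is {\it $W$-null} if $W\wedge f$ is null-homotopic. We write $X\le_WY$ if the composite
$$e(X,Y)\colon X_+\longrightarrow\Sph\longrightarrow\wt Y$$
is $W$-null. This means that there is a map $W\wedge\wt X\to W\wedge\wt Y$ under $W$. Hence $\le_W$ is a preorder, it is compatible with joins, and $X\to Y$ implies $X\le_WY$. If $W$ is an $E_1$-ring in $\Cat$, then $X\le_WY$ if and only if $e(X,Y)$ vanishes in $[X_+,W\wedge\wt Y]$, and the above map can then be chosen $W$-linear. Put
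$$\delta_W(X,Y)=\inf\{r/k\mid k\ge1,\ r\ge0,\ X^{*k}\le_WY^{*k}*S^{r-1}\}.$$
Define $\delta(X,Y)$ in the same way, with $\to$ in place of $\le_W$. The sequence $r_k$ in Theorem \ref{thm:main} is subadditive, so $r_k/k$ converges to $\delta(X,Y)$. Clearly $\delta\ge\delta_\Sph\ge\delta_W$.

\begin{lem}\label{lem:cat}
If $X^{*k}*S^{t-1}\le_WY^{*k}*S^{r+t-1}$ for some $t$, then $\delta_W(X,Y)\le r/k$. The same holds for $\to$ and $\delta$.
\end{lem}
\begin{proof}
Applying the hypothesis $j$ times gives $X^{*jk}*S^{t-1}\le_WY^{*jk}*S^{jr+t-1}$. Thus $\delta_W(X,Y)\le(jr+t)/jk$ for every $j$.
\end{proof}

\begin{lem}\label{lem:stable}
We have $\delta=\delta_\Sph$.
\end{lem}
\begin{proof}
Suppose that $X^{*k}\le_\Sph Y^{*k}*S^{r-1}$. Put $Z=X^{*k}*S^{t-1}$ and $Z'=Y^{*k}*S^{r+t-1}$. We use the standard argument in the stable range. A null-homotopy of $e(Z,Z')$ is a $\ZZ_2$-map from $Z$ to the space of paths in $\Omega^\infty\Sigma^\infty\wt{Z'}$ between the two points of $S^0$. The rays of the cone define a $\ZZ_2$-map from $Z'$ to this path space. It is $(2t-3)$-connected by the Freudenthal theorem, since $Z'$ is $(t-2)$-connected. For large $t$ we have $\dim Z\le2t-3$, and obstruction theory gives $Z\to Z'$. Now apply Lemma \ref{lem:cat}.
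\end{proof}

\begin{lem}\label{lem:max}
We have $\delta_W(X\sqcup Y,\emptyset)=\max\{\delta_W(X,\emptyset),\delta_W(Y,\emptyset)\}$.
\end{lem}
\begin{proof}
Only ``$\le$'' needs a proof. Suppose that $X'=X^{*k}$ and $Y'=Y^{*k}$ satisfy $X',Y'\le_WS^{r-1}$. Let $l\ge1$ and $m=kl$.

A point of the cone on $X^{*m}$ has the form $(t_ix_i)_{i=1}^m$ with $t_i\ge0$. Let $s_1\ge\dots\ge s_m$ be the $t_i$ in decreasing order, and put $s_{m+1}=0$. When $s_j>s_{j+1}$, let $i(j)$ be the least $i$ with $t_i\ge s_j$. The formula
$$(t_ix_i)_i\longmapsto\big((s_j-s_{j+1})\,x_{i(j)}\big)_j$$
is continuous and homogeneous, and sends only the apex to the apex. So it defines a $\ZZ_2$-map of $X^{*m}$ to itself. This map sends a point with at most $j$ nonzero coordinates into the join of the first $j$ factors. Apply it, and the corresponding map for $Y$, to $(X\sqcup Y)^{*m}\subset X^{*m}*Y^{*m}$. We obtain
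$$(X\sqcup Y)^{*m}\longrightarrow V=\bigcup_{i=1}^l(X')^{*i}*(Y')^{*(l+1-i)}\subset(X')^{*l}*(Y')^{*l}.$$

Define $V_0$ like $V$, with $S^{r-1}$ in place of both $X'$ and $Y'$. The space $\wt V$ is the homotopy colimit of a part of the cube $i_{X'}^{\wedge l}\wedge i_{Y'}^{\wedge l}$. After smashing with $W$, we can map this cube to the cube $(a^r)^{\wedge2l}$, one factor at a time, by maps under $W$. Hence $V\le_WV_0$. Since $\dim V_0=r(l+1)-1$, we have $V_0\to S^{r(l+1)-1}$. Therefore $\delta_W(X\sqcup Y,\emptyset)\le r(l+1)/kl$. Let $l$ tend to infinity.
\end{proof}

\subsection{Complex oriented theories}\label{sec:R}
Let $R$ be an $E_\infty$-ring spectrum with $\pi_*R=R_0[\beta^{\pm1}]$, where $|\beta|=2$ and $R_0$ is a domain of characteristic zero. We shall use periodic complex cobordism $MUP$, complex $K$-theory $KU$, and periodic integral cohomology. Put $P=F(\CC P^\infty_+,R)$ and fix a complex orientation, so that $\pi_0P=R_0[[x]]$. Write
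$$[2](x)=xg,\qquad g=2+xy\qquad(y\in\pi_0P).$$
The Gysin sequence gives $R^h\simeq P/xg$. The map $P\to R^h$ makes $R$ a commutative $P$-algebra in $\Cat$. Under the Thom equivalence $R\wedge S^{2\sigma}\simeq R$, the map $a^2$ is multiplication by $x$. For a $P$-module $T$ put
$$T^\flat=T\otimes_PR\in\Cat.$$
The underlying spectrum of $T^\flat$ is $T/x$.

\begin{lem}\label{lem:flat}
The spectrum $(T^\flat)^h$ is the $x$-completion of $T/xg$.
\end{lem}
\begin{proof}
Multiplication by $x$ is null on the underlying spectrum of $T^\flat$. So $T^\flat$ is $x$-complete, and hence so is $(T^\flat)^h$. Modulo $x$, the natural map $T\otimes_PR^h\to(T^\flat)^h$ becomes $T\otimes_PF(S^1_+,R)^h\to F(S^1_+,T^\flat)^h$. This is an equivalence because $S^1$ is finite and free.
\end{proof}

Let $P'=P[t_1,t_2,\dots]$ be the monoid algebra over $P$ of the discrete monoid of monomials in finitely or countably many variables. It is an $E_\infty$-ring with homotopy in even degrees. For $f_i\in\pi_0P'$ we write $P'/(f_1,\dots,f_m)$ for the tensor product over $P'$ of the cofibres $P'/f_i$. For an infinite sequence we take the colimit. The quotient of an even $E_\infty$-ring $P'$ by a non-zero-divisor admits the structure of an $E_1$-algebra over $P'$ (see \cite{Angeltveit} or \cite{HW}). For a regular sequence we choose such a structure on each $P'/f_i$, and give $P'/(f_1,f_2,\dots)$ the induced structure.

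\section{Joins and nilpotence}

In this section we study how $\delta_W$ depends on $W$.

\begin{lem}\label{lem:key}
Suppose that $X\le_WY$, and put $c=\dim X+1$. Let $k\ge1$ and $n\ge0$, and put $Y'=Y^{*k}*S^{nc-1}$. Then there are $W$-null maps
$$J_{n+1}\longrightarrow J_n\longrightarrow\cdots\longrightarrow J_0=\Sph$$
such that $e(X^{*k},Y')$ lifts to $J_{n+1}\wedge\wt{Y'}$.
\end{lem}
\begin{proof}
Let $D\wt Y$ be the dual of $\wt Y$. Put $I=D\wt Y\wedge X_+$, and let $\iota\colon I\to\Sph$ be the adjoint of $e(X,Y)$. It is $W$-null. Let $Q$ be the cofibre of the composite $I\wedge X_+\to I\to\Sph$. The diagonal of $X$ and the coevaluation of $\wt Y$ lift $e(X,Y)$ to $\wt Y\wedge I\wedge X_+$. Hence there is a map $\wt X\to\wt Y\wedge Q$ under $\Sph$, and so a map
\begin{equation}\label{eq:Q}
\wt X^{\wedge k}\longrightarrow\wt Y^{\wedge k}\wedge Q^{\wedge k}\quad\text{under }\Sph.
\end{equation}

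The spectrum $I$ is built from finitely many free cells. So for large $m$ the map $\Sigma^m\iota$ is represented by an inclusion $I'\subset U$ of finite pointed $\ZZ_2$-CW-complexes, where $U$ is a mapping cylinder equivalent to $S^m$ with trivial action. Then $\Sigma^mQ$ is represented by
$$Q'=(U\wedge S^0)\cup(I'\wedge\wt X)\subset U\wedge\wt X.$$
Let $J^k_j\subset U^{\wedge k}$ consist of the points with at least $j$ coordinates in $I'$, and put $J_j=\Sigma^{-mk}J^k_j$. Let $F\subset\wt X^{\wedge k}$ consist of the points with at most $n$ coordinates outside $S^0$. Counting coordinates, we have
$$(Q')^{\wedge k}\subset(U^{\wedge k}\wedge F)\cup(J^k_{n+1}\wedge\wt X^{\wedge k}).$$
The space $F$ is obtained from $S^0$ by attaching free cells of dimension at most $nc$. Thus $a^{nc}$ extends to a $\ZZ_2$-map $F\to S^{nc\sigma}$, and further to a $\ZZ_2$-map from $\wt X^{\wedge k}$ to the reduced cone $CS^{nc\sigma}$. This sends $(Q')^{\wedge k}$ into
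$$(U^{\wedge k}\wedge S^{nc\sigma})\cup(J^k_{n+1}\wedge CS^{nc\sigma})=(U^{\wedge k}\cup CJ^k_{n+1})\wedge S^{nc\sigma}.$$
We have obtained a map $Q^{\wedge k}\to(\Sph/J_{n+1})\wedge S^{nc\sigma}$ under $\Sph$. With \eqref{eq:Q} it gives a map $\wt X^{\wedge k}\to(\Sph/J_{n+1})\wedge\wt{Y'}$ under $\Sph$. Hence $e(X^{*k},Y')$ vanishes in $(\Sph/J_{n+1})\wedge\wt{Y'}$, and the required lift exists.

It remains to see that $J^k_{j+1}\to J^k_j$ is $W$-null for $j\ge0$. We use induction on $k$. For $k=0$ the source is a point. In general $J_j^k$ is the pushout of
$$I'\wedge J^{k-1}_{j-1}\longleftarrow I'\wedge J^{k-1}_j\longrightarrow U\wedge J^{k-1}_j,$$
where $J^{k-1}_{-1}=J^{k-1}_0$. Fix a null-homotopy of $W\wedge I'\to W\wedge U$. It gives splittings
$$W\wedge J^k_j\simeq\big(W\wedge I'\wedge(J^{k-1}_{j-1}/J^{k-1}_j)\big)\oplus\big(W\wedge U\wedge J^{k-1}_j\big),$$
compatible with the transition maps from $j+1$ to $j$. On the first summand the transition map is induced by a constant map. On the second it is null by the induction hypothesis.
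\end{proof}

\begin{prop}\label{prop:thick}
For a cofibre sequence $W'\to W\to W''$ in $\Cat$ we have $\delta_W\le\max\{\delta_{W'},\delta_{W''}\}$.
\end{prop}
\begin{proof}
Take $k_0$ and $r$ such that $X_0=X^{*k_0}$ and $Y_0=Y^{*k_0}*S^{r-1}$ satisfy $X_0\le_{W'\oplus W''}Y_0$. The ratio $r/k_0$ can be taken arbitrarily close to the maximum of $\delta_{W'}(X,Y)$ and $\delta_{W''}(X,Y)$. A $W''$-null map followed by a $W'$-null map is $W$-null. So Lemma \ref{lem:key} with $n=1$ gives $X_0^{*k}\le_WY_0^{*k}*S^{c-1}$ for all $k$, with $c$ independent of $k$. Hence $\delta_W(X,Y)\le r/k_0$.
\end{proof}

We say that $W$ is {\it built from} $W_1,\dots,W_m$ if it is obtained from direct sums of their shifts by finitely many cofibre sequences and retracts. Proposition \ref{prop:thick} shows that then $\delta_W\le\max_i\delta_{W_i}$.

We need the following form of the nilpotence theorem \cite{DHS}. It is due to Hopkins and Smith, and a proof is given in \cite{Mathew}.

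\begin{thm}[Hopkins--Smith]\label{thm:HS}
There are positive integers $\nu(d)$ with $\nu(d)/d\to0$ such that, for every connective $2$-local spectrum $E$, every element of $\pi_dE$ of Adams--Novikov filtration at least $\nu(d)$ is zero.
\end{thm}

\begin{prop}\label{prop:MU}
We have $\delta=\delta_{MU}=\delta_{MUP}$.
\end{prop}
\begin{proof}
The second equality holds because $MUP$ is a sum of shifts of $MU$. By Lemma \ref{lem:stable}, the first follows if $X\le_{MU}Y$ always implies $\delta_\Sph(X,Y)=0$. We may assume that $X$ is not empty.

Apply Lemma \ref{lem:key} with $W=MU$ and $n=\nu(kc)$. The class $e(X^{*k},Y')$ lies in $\pi_0E$, where $E=F(X^{*k}_+,\wt{Y'})^h$ is a finite spectrum and $\Sigma^{kc}E$ is connective. The class factors through $n+1$ successive $MU$-null maps of spectra, so its Adams--Novikov filtration exceeds $n$. By Theorem \ref{thm:HS} it vanishes $2$-locally. On the other hand, it factors through a smash multiple of $a\colon\Sph\to S^\sigma$. The map $a$ is null after inverting $2$, since $(\ZZ_2)_+\to\Sph$ then has a section. Therefore $e(X^{*k},Y')=0$. Thus $\delta_\Sph(X,Y)\le c\,\nu(kc)/k$, which tends to zero.
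\end{proof}

\section{Hedetniemi indices from ring spectra}

Let $R$ and $P$ be as in Section \ref{sec:R}.

\begin{dfn}
A {\it valuation algebra} is a quotient $A=P[t_1,t_2,\dots]/(f_1,f_2,\dots)$ by a regular sequence such that $g=0$ in $\pi_0A$, the element $x$ is a non-zero-divisor of $\pi_0A$, and the $x$-adic completion $O$ of $\pi_0A$ is a valuation ring.
\end{dfn}

Fix such an $A$, and let $\xi\in O$ be the image of $x$. Since $O$ is $\xi$-adically complete, its fraction field is $O[1/\xi]$. This field has a unique real valuation $v$ which is nonnegative on $O$ and satisfies $v(\xi)=2$. Every element with $v>0$ belongs to $O$. Let $\widehat A$ be the $x$-completion of $A$, and put $\Lambda=(A^\flat)^h$ and $\Lambda_*=\pi_*\Lambda$. All modules in this section are left modules.

\begin{lem}\label{lem:ring}
There is an equivalence $A^\flat\wedge S^\sigma\simeq\Sigma A^\flat$ of $A^\flat$-modules. Let $\epsilon\in\Lambda_{-1}$ correspond to $a$ under it. Then $\Lambda_*$ is commutative in the ungraded sense, it is free over $O[\beta^{\pm1}]$ with basis $1,\epsilon$, and $\beta\epsilon^2$ is a unit multiple of $\xi$.
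\end{lem}
\begin{proof}
Since $xg=0$ in $\pi_0A$, Lemma \ref{lem:flat} gives $\Lambda\simeq\widehat A\oplus\Sigma\widehat A$ as an $\widehat A$-module. So $\Lambda_0=O$, and $\Lambda_*$ has no $\xi$-torsion. The cofibre sequence $(\ZZ_2)_+\to\Sph\to S^\sigma$ gives a cofibre sequence
$$A/x\longrightarrow\Lambda\xrightarrow{\;a\;}(A^\flat\wedge S^\sigma)^h.$$
The first map is zero on homotopy groups, because $\pi_*(A/x)=(O/\xi)[\beta^{\pm1}]$ is killed by $\xi$. Hence the boundary map is surjective. Up to sign, the boundary map is restriction to the underlying spectrum. So some class in $\pi_1(A^\flat\wedge S^\sigma)^h$ restricts to $1$. It defines a module map $\Sigma A^\flat\to A^\flat\wedge S^\sigma$, which is an equivalence on underlying spectra and hence in $\Cat$.

The long exact sequence now reads
$$0\longrightarrow\Lambda_{j+1}\xrightarrow{\;\cdot\epsilon\;}\Lambda_j\longrightarrow\pi_j(A/x)\longrightarrow0.$$
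It shows that $\Lambda_{-1}=O\epsilon$ and $\Lambda_1\epsilon=\xi O$. Finally, write $\epsilon b=\varphi(b)\epsilon$ for $b\in O$. The ring endomorphism $\varphi$ fixes the image of $\pi_0P[t_1,t_2,\dots]$, since this image is central. The image is dense and contains $\xi$, so $\varphi$ is the identity.
\end{proof}

It follows that every nonzero homogeneous element of $\Lambda_*[1/\xi]$ is invertible. We extend $v$ multiplicatively to these elements by $v(\beta)=0$ and $v(\epsilon)=1$. Then
\begin{equation}\label{eq:cond}
\text{every homogeneous $b\in\Lambda_*[1/\xi]$ with $v(b)\ge2$ belongs to $\Lambda_*$.}
\end{equation}

Put $M(X)=(A^\flat\wedge\wt X)^h$. The fibre of $\Lambda\to M(X)$ is a finite extension of shifts of $A/x$. Hence $\pi_*M(X)[1/\xi]$ is free over $\Lambda_*[1/\xi]$ on the class $i_X$. For a module map $\varphi\colon\Sigma^jA^\flat\wedge\wt X\to A^\flat\wedge\wt Y$, with $j\in\ZZ$ arbitrary, define $\deg\varphi\in\Lambda_*[1/\xi]$ by $\varphi_*(i_X)=(\deg\varphi)\,i_Y$. Put
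$$d(X,Y)=\inf_\varphi v(\deg\varphi).$$
Up to sign, degrees multiply under composition and are unchanged by smashing with $\wt Z$. Hence
\begin{equation}\label{eq:d}
d(X,Z)\le d(X,Y)+d(Y,Z),\qquad d(X*Z,Y*Z)\le d(X,Y).
\end{equation}
Note that $d(X,\emptyset)$ is the infimum of $v$ on the homogeneous elements of $\Lambda_*$ which {\it vanish on $X$}, that is, map to zero in $\pi_*F(X_+,A^\flat)^h$. In particular $d(S^{n-1},\emptyset)=n$ by Lemma \ref{lem:ring}.

\begin{lem}\label{lem:dual}
The numbers $d(X,\emptyset)$ and $d(\emptyset,X)$ are finite, and their sum lies in $[0,2]$. The sum is zero if $\xi$ generates the maximal ideal of $O$.
\end{lem}
\begin{proof}
The module $A^\flat\wedge(\ZZ_2)_+$ is the fibre of $\epsilon$. So $A^\flat\wedge\wt X$ lies in the thick subcategory generated by $A^\flat$. It follows that $M=M(X)$ is perfect over $\Lambda$, hence over $\widehat A$, and that $A^\flat$-module maps $A^\flat\wedge\wt X\to A^\flat$ correspond to $\Lambda$-module maps $M\to\Lambda$.

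We claim that every homogeneous $\Lambda_*$-linear map $\pi_*M\to\Lambda_*$ is induced by a module map. The coefficient of $\epsilon$ in a product defines a perfect pairing on $\Lambda_*$ over $O[\beta^{\pm1}]$. So $\Lambda$ is a shift of the coinduced module $F_{\widehat A}(\Lambda,\widehat A)$. By adjunction, it suffices to realize every $O[\beta^{\pm1}]$-linear functional on $\pi_*M$ by a map of $\widehat A$-modules. Since $O$ is a valuation ring and $M$ is perfect, $\pi_*M$ is finitely presented and has projective dimension at most one. So the claim follows from the universal coefficient sequence.

Let $\mathfrak a\subset\Lambda_*[1/\xi]$ be the image of $\pi_*M$. In each degree it is a nonzero cyclic $O$-module. Choose a homogeneous $u\in\mathfrak a$ of least valuation. Then $d(\emptyset,X)=v(u)$. By \eqref{eq:cond} we have $\xi u^{-1}\mathfrak a\subset\Lambda_*$, so the claim gives $d(X,\emptyset)\le2-v(u)$. If $\xi$ generates the maximal ideal, then $\Lambda_*$ contains all homogeneous elements with $v\ge0$, and we can omit the factor $\xi$. The lower bound follows from \eqref{eq:d} and $d(\emptyset,\emptyset)=0$.
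\end{proof}

\begin{prop}\label{prop:local}
The limit $h_A(X)=\lim_kd(X^{*k},\emptyset)/k$ exists and is a Hedetniemi index. It satisfies
\begin{equation}\label{eq:local}
\delta_{A^\flat}(X,Y)=\max\{0,\,h_A(X)-h_A(Y)\}.
\end{equation}
Moreover $h_A(X)\le d(X,\emptyset)$, with equality if $\xi$ generates the maximal ideal of $O$.
\end{prop}
\begin{proof}
By \eqref{eq:d}, both $d(-,\emptyset)$ and $d(\emptyset,-)$ are subadditive under joins. With Lemma \ref{lem:dual} this shows that $h_A$ exists, that it is both subadditive and superadditive, and that $-d(\emptyset,X)\le h_A(X)\le d(X,\emptyset)$. The last assertion follows. Clearly $h_A(S^0)=1$.

If $X\le_{A^\flat}Y$, then $d(X^{*k},Y^{*k})\le0$ for all $k$, and so $h_A(X)\le h_A(Y)$. This proves monotonicity and the inequality ``$\ge$'' in \eqref{eq:local}.

For the other inequality, let $r\ge0$ and $r/k>h_A(X)-h_A(Y)$. Put $X'=X^{*kl}$ and $Y'=Y^{*kl}*S^{rl-1}$. For large $l$ we have
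$$d(X',Y')\le d(X',\emptyset)-d(Y',\emptyset)+2<-2.$$
Take a module map whose degree has valuation less than $-2$. By \eqref{eq:cond} the inverse of this degree lies in $\Lambda_*$. Composing with the corresponding endomorphism of $A^\flat$, we get a module map $\varphi\colon A^\flat\wedge\wt{X'}\to A^\flat\wedge\wt{Y'}$ with $\deg\varphi=1$. The class $\varphi_*(i_{X'})-i_{Y'}$ is killed by some power $x^t$, and hence by $a^{2t}$. Thus $\varphi\wedge S^{2t\sigma}$ is a map under $A^\flat$. Lemma \ref{lem:cat} now gives $\delta_{A^\flat}(X,Y)\le r/k$.

It remains to treat products. The formula
$$tp+(1-t)q\longmapsto(1-|2t-1|)\,(p,q)+|2t-1|\,z,$$
where $z=p$ for $t>1/2$ and $z=q$ for $t<1/2$, defines a $\ZZ_2$-map
$$X*Y\longrightarrow(X\times Y)*(X\sqcup Y).$$
By \eqref{eq:local} and Lemma \ref{lem:max}, we have $h_A(X\sqcup Y)=\max\{h_A(X),h_A(Y)\}$. So additivity gives $h_A(X\times Y)\ge\min\{h_A(X),h_A(Y)\}$. The projections give the opposite inequality.
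\end{proof}

\section{Koszul modules and valuation rings}

In this section $R=MUP$. Thus $R_0=\LL=\ZZ[b_1,b_2,\dots]$, where we take $b_1$ to be the coefficient of $x^2$ in $[2](x)$. Since $y\equiv b_1$ modulo $x$, the ring $\pi_0P$ is the $x$-adic completion of its polynomial subring
$$\Pi=\ZZ[x,y,b_2,b_3,\dots],$$
and this subring contains $g$. By continuity, the elements of $\VV$ correspond to the valuations of $\Pi/g$ with $v(x)=2$. Over each Noetherian subring $\ZZ[x,y,b_2,\dots,b_n]$, the ring $\pi_0P$ is the completion of a free module, and so it is flat. Hence $\pi_0P$ is flat over $\Pi$.

Fix $X$ and $Y$, and abbreviate $\delta_{T^\flat}(X,Y)$ to $\delta(T)$ for a $P$-module $T$. The {\it Koszul module} of a finite presentation $\Pi[t_1,\dots,t_n]/(f_1,\dots,f_m)$ is $P[t_1,\dots,t_n]/(f_1,\dots,f_m)$. Here the sequence need not be regular. For a commutative $\Pi$-algebra $C$, let $\delta_C=\delta_C(X,Y)$ be the infimum of $\delta(K)$ over the Koszul modules $K$ of all finitely presented algebras that map to $C$. It is immediate that a homomorphism $C\to C'$ gives $\delta_{C'}\le\delta_C$, and that
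\begin{equation}\label{eq:colim}
\delta_C=\inf_\lambda\delta_{C_\lambda}\quad\text{if $C$ is the filtered colimit of the $C_\lambda$.}
\end{equation}

\begin{lem}\label{lem:pres}
If $K$ is a Koszul module of a finitely presented algebra $C$, then $\delta_C=\delta(K)$.
\end{lem}
\begin{proof}
We use two standard facts. First, $f^2$ acts as zero on the cofibre of $f$. So every element of the ideal of relations acts nilpotently on a Koszul module. Second, if $f^n$ acts as zero on $T$, then $T$ is a retract of $T/f^n$, and so it is built from $T/f$.

Write $C=\Pi[s]/(f)$, where $s$ and $f$ are tuples. Let $C'=\Pi[t]/(f')$ have Koszul module $K'$, and let $C'\to C$ be given by $t\mapsto p(s)$. As a $P$-module, $K$ is equivalent to $P[s,t]/(t-p(s),f)$. The elements of $f'$ act nilpotently on the latter. So $K$ is built from $P[s,t]/(t-p(s),f,f')$. This module is built from $P[s,t]/(f')$, which is a sum of copies of $K'$. Therefore $\delta(K)\le\delta(K')$.
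\end{proof}

\begin{lem}\label{lem:cover}
Let $C$ be a $\Pi$-algebra and $p,q\in C$. In each of the following cases, at least one of the listed algebras $C'$ satisfies $\delta_{C'}=\delta_C$.
\begin{enumerate}
\item $C/p$ and $C/q$, provided that $pq=0$.
\item $C[t]/(pt-q)$ and $C[t]/(qt-p)$.
\item $C[t]/(f)$, where $f$ is monic of positive degree.
\end{enumerate}
\end{lem}
\begin{proof}
We have to bound $\delta_C$ by the maximum of the $\delta_{C'}$. By \eqref{eq:colim} we may assume that $C$ is finitely presented. Let $K$ be a Koszul module of $C$, defined over $P'=P[s]$, and lift $p$, $q$, and the coefficients of $f$ to $\Pi[s]$. By Lemma \ref{lem:pres}, it suffices to build $K$ from Koszul modules of the listed algebras.

In case (1), $pq$ acts nilpotently on $K$, and $K/pq$ is built from $K/p$ and $K/q$. In case (3), $K[t]/f$ is a nonempty sum of copies of $K$. In case (2), consider the homotopy commutative square of free $P'$-modules
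$$\begin{CD}
P'[t]\oplus t^{-1}P'[t^{-1}] @>>> P'[t^{\pm1}]\\
@V{pt-q}VV @VV{pt-q}V\\
P'[t]\oplus P'[t^{-1}] @>>> P'[t^{\pm1}].
\end{CD}$$
The upper map is an equivalence, and the fibre of the lower map is $P'$. Take vertical cofibres and tensor with $K$. We get a cofibre sequence
$$K\longrightarrow K[t]/(pt-q)\oplus K[t^{-1}]/(p-qt^{-1})\longrightarrow K[t^{\pm1}]/(pt-q).$$
The last term is the mapping telescope of $t$ on $K[t]/(pt-q)$, so it is built from that module. This proves (2).
\end{proof}

Call a $\Pi$-algebra $O$ {\it admissible} if it is a countable valuation ring with algebraically closed fraction field, $g=0$ in $O$, and $x$ is neither zero nor a unit in $O$.

\begin{prop}\label{prop:chev}
If $\delta(X,Y)>0$, then $\delta_O(X,Y)=\delta(X,Y)$ for some admissible $O$.
\end{prop}
\begin{proof}
Put $C_0=\Pi/xg$. Since $xg=0$ in $\pi_0R^h$, we have $(P/xg)^\flat\simeq R\oplus\Sigma R$. So $\delta_{C_0}=\delta(X,Y)$ by Proposition \ref{prop:MU}.

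Using Lemma \ref{lem:cover}, construct countable algebras $C_0\to C_1\to\cdots$ with the same value of $\delta$. Arrange the steps so that every pair with product zero, every pair of elements, and every nonconstant monic polynomial that occurs at some stage is later treated by (1), (2), and (3), respectively. Let $O$ be the colimit. Then $\delta_O=\delta(X,Y)>0$ by \eqref{eq:colim}, and in particular $O\ne0$. By construction $O$ is a domain, of any two elements one divides the other, and every nonconstant monic polynomial has a root. So $O$ is a countable valuation ring with algebraically closed fraction field.

We have $\delta_{\Pi/x}=0$, since $a^4$ is $(R/x)$-null. We also have $\delta_{\Pi[1/x]}=0$, since the underlying spectrum of $(P[t]/(xt-1))^\flat$ is zero. Hence $x$ is neither zero nor a unit in $O$. Finally, $xg=0$ gives $g=0$.
\end{proof}

To realize admissible algebras by ring spectra, we use de Jong's theorem \cite[Theorems 4.1 and 8.2]{deJong}: for every finitely generated domain $C$ there is a proper, dominant, generically finite morphism $Z\to\operatorname{Spec}C$ with $Z$ integral and regular.

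\begin{lem}\label{lem:reg}
Every admissible algebra $O$ is a quotient of $\Pi[t_1,t_2,\dots]$ by a regular sequence.
\end{lem}
\begin{proof}
Let $C\subset O$ be a finitely generated subring, and let $Z$ be as above. Embed the function field of $Z$ into the fraction field of $O$ over $C$. By the valuative criterion of properness, we get a morphism $\operatorname{Spec}O\to Z$. It factors through an affine open subset, since $O$ is local. Thus $C$ is contained in a regular finitely generated subring of $O$.

Enumerate the elements of $O$. We construct regular finitely generated rings $C_i$ with compatible maps to $O$, starting from $C_1=\ZZ[x,y]$. Given $C_i$, take a regular finitely generated subring $C'\subset O$ which contains the images of $C_i$ and $b_{i+1}$ and the $i$-th element of $O$. Adjoining finitely many new variables $t$, choose a surjection $C_i[b_{i+1},t]\to C'$. Let $\mathfrak q$ be the preimage of the maximal ideal of $O$. Both rings are regular, so at $\mathfrak q$ the kernel is generated by a regular sequence. The same is true after inverting some $u\notin\mathfrak q$, and $u$ maps to a unit of $O$. Put $C_{i+1}=C'[1/u]\subset O$. It is the quotient of $C_i[b_{i+1},t,t']$ by the regular sequence consisting of $ut'-1$ followed by the above sequence.

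The colimit of the $C_i$ is $O$. Adjoining variables preserves regular sequences, so the concatenation of all these sequences is the required one.
\end{proof}

For a presentation as in Lemma \ref{lem:reg}, put $A=P[t_1,t_2,\dots]/(f_1,f_2,\dots)$. By flatness, $A$ is a valuation algebra with $\pi_0A=\pi_0P\otimes_\Pi O$, and $\pi_0\widehat A$ is the $x$-adic completion of $O$. The ring $A$ is the colimit of the rings $A_m=P[t_1,t_2,\dots]/(f_1,\dots,f_m)$. The functor $[X_+,-]$ commutes with filtered colimits, so $\delta(A)=\inf_m\delta(A_m)$. Each $A_m$ is a sum of copies of the Koszul module of a finite part of the presentation. Thus Lemma \ref{lem:pres} and \eqref{eq:colim} give $\delta(A)=\delta_O$. By Proposition \ref{prop:local}, the Hedetniemi index $h_A$ depends only on $O$. We denote it by $h_O$, and we have
\begin{equation}\label{eq:O}
\delta_O(X,Y)=\max\{0,\,h_O(X)-h_O(Y)\}.
\end{equation}

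\begin{lem}\label{lem:rigid}
Let $h$ and $h'$ be Hedetniemi indices. If
$$h'(X)-h'(Y)\le\max\{0,h(X)-h(Y)\}$$
for all $X$ and $Y$, then $h'=h$.
\end{lem}
\begin{proof}
Taking $Y=\emptyset$ gives $h'\le h$. Taking $X$ to be a sphere of large dimension gives $h'\ge h$.
\end{proof}

In particular, $h_O=h_{O'}$ whenever there is a homomorphism $O\to O'$ of admissible $\Pi$-algebras.

\begin{dfn}\label{dfn:hv}
For $v\in\VV$, extend $v$ to an algebraic closure of the fraction field of $\Pi/\{v=\infty\}$, and let $O_v$ be the valuation ring of this extension. It is admissible, and it is unique up to isomorphism. We put $h_v=h_{O_v}$.
\end{dfn}

\begin{lem}\label{lem:rank}
For every admissible $O$ there is $v\in\VV$ with $h_O=h_v$.
\end{lem}
\begin{proof}
The valuation ring $O/\bigcap_nx^nO$ carries a nonnegative real valuation with $v(x)=2$, finite on nonzero elements. Its restriction to $\Pi$ is an element $v$ of $\VV$. The fraction field of $O/\bigcap_nx^nO$ is algebraically closed. Let $O'$ be the valuation ring of $v$ in this field. Then $O'$ is admissible, and both $O$ and $O_v$ map to it.
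\end{proof}

\section{Proofs of Theorems \ref{thm:class} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Every $h_v$ is a Hedetniemi index, so $\delta(X,Y)\ge h_v(X)-h_v(Y)$. This proves the formula if $\delta(X,Y)=0$. If $\delta(X,Y)>0$, then equality holds for some $v$ by Proposition \ref{prop:chev}, \eqref{eq:O}, and Lemma \ref{lem:rank}.

(2) Apply (1) to $X*S^{N-1}$ and $Y$ with $N>\dim Y+1$. We see that $h_v(X)-h_v(Y)$ attains its maximum, and by assumption this maximum is negative. Since $h_v(X)\le\dim X+1$, there is $m$ such that $(m+1)h_v(X)\le mh_v(Y)$ for all $v$. The assumption also shows that $Y$ is not empty, and so $S^0\to Y$. By (1) there are integers $s_j=o(j)$ with
$$X^{*(m+1)j}\longrightarrow Y^{*mj}*S^{s_j-1}\longrightarrow Y^{*(mj+s_j)}.$$
Take $j=\lceil k/(m+1)\rceil$. For large $k$ we have $mj+s_j\le k$, and hence $X^{*k}\to Y^{*k}$.
\end{proof}

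\begin{proof}[Proof of Theorem \ref{thm:class}]
The first assertion was shown in Section 5. Let $h$ be a Hedetniemi index. Write $[X]$ for the function $v\mapsto h_v(X)$ on $\VV$, and let $\Gamma$ be the group of all functions $[X]-[Y]$. It contains the integer constants. If $[X]\le[Y]$, then $\delta(X,Y)=0$ by Theorem \ref{thm:main}, and so $h(X)\le h(Y)$. Thus
$$\ell([X]-[Y])=h(X)-h(Y)$$
is a well-defined order-preserving homomorphism $\Gamma\to\mathbb R$ with $\ell(1)=1$. The identity
$$\min\{[X]-[Y],\,[X']-[Y']\}=[(X*Y')\times(X'*Y)]-[Y*Y']$$
shows that $\Gamma$ is closed under minima and maxima, and that $\ell$ preserves them.

Given $X_1,\dots,X_m$ and a positive integer $N$, consider
$$\varphi=\max_i\big|N[X_i]-\lfloor Nh(X_i)\rfloor\big|\in\Gamma.$$
We have $\ell(\varphi)<1$, so $\varphi(v)<1$ for some $v$. For this $v$ we have $|h_v(X_i)-h(X_i)|<2/N$ for all $i$. There are only countably many $\ZZ_2$-homotopy types of $\ZZ_2$-complexes. Hence $h$ is the pointwise limit of a sequence $h_{v_j}$.

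Let $O^*$ be the ultraproduct of the $O_{v_j}$ with respect to a nonprincipal ultrafilter. It is a valuation ring with algebraically closed fraction field. The elements of $O^*$ that are algebraic over the field generated by the image of $\Pi$ form an admissible algebra $O$. A finitely presented algebra that maps to $O$ also maps to $O_{v_j}$ for infinitely many $j$. Therefore
$$\delta_O(X,Y)\ge\lim_{j\to\infty}\delta_{O_{v_j}}(X,Y)\ge h(X)-h(Y).$$
By \eqref{eq:O} and Lemma \ref{lem:rigid} we have $h=h_O$. Now apply Lemma \ref{lem:rank}.
\end{proof}

\section{Proof of Theorem \ref{thm:log}}

Let $L$ be the complex line bundle over $X/\ZZ_2$ associated with $\sigma\otimes\CC$. Its Euler class is $x$. We use two particular Hedetniemi indices, given by the valuation algebra $A=P/g$ for two choices of $R$.

If $R$ is periodic integral cohomology, then $g=2$, $O=\mathbb F_2[[x]]$, and $A^\flat$ is periodic mod $2$ cohomology. By Proposition \ref{prop:local}, the resulting index $h_H(X)$ is the least $n$ with $w_1^n=0$.

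If $R=KU$, we take $x=L-1$. Then $g=1+L$, the ring $O$ is the ring of $2$-adic integers, and $\xi=-2$. The resulting index $h_K(X)$ is the least $n$ such that $\epsilon^n$ vanishes on $X$.

\begin{lem}\label{lem:K}
If $h_K(X)\le2m+1$, then $2^m(L-1)=0$ in $KU^0(X/\ZZ_2)$, and $\rho(X)\le2^{m+1}$.
\end{lem}
\begin{proof}
By assumption the class $a^{2m+1}\in[X_+,KU\wedge S^{(2m+1)\sigma}]$ vanishes with coefficients in $KU/g$. So it is a multiple of $g$. The class $g=1+L$ is the transfer of $1$, and hence $ag=0$. Thus $a^{2m+2}$ vanishes on $X$ in $K$-theory. This says that $x^{m+1}=(-2)^m(L-1)$ is zero.

Put $N=2^m$. The sum of $N$ copies of $L$ is now stably trivial, so its top Chern class $x^N$ in $MU^{2N}(X/\ZZ_2)$ is zero. This means that $X\le_{MU}S^{2N-1}$. Proposition \ref{prop:MU} gives $\rho(X)=\delta(X,\emptyset)\le2N$.
\end{proof}

\begin{lem}\label{lem:U}
Let $N=2^m$, and let $X$ be the unitary group $U(N)$ with the involution $u\mapsto-u$. Then $\rho(X)\ge2N$, and $h_v(X)\le m\,v(2)+2$ for all $v\in\VV$.
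\end{lem}
\begin{proof}
The space $X/\ZZ_2$ is homotopy equivalent to the frame bundle of $L^{\oplus N}$ over $B\ZZ_2$. In the mod $2$ Serre spectral sequence of this bundle, the exterior generators of $H^*(U(N))$ transgress to the Chern classes $\binom Njw_1^{2j}$ (compare \cite{BB}). These vanish for $0<j<N$. So there is no differential before $d_{2N}$, and $w_1^{2N-1}\ne0$. Hence $\rho(X)\ge h_H(X)\ge2N$.

The bundle $L^{\oplus N}$ is trivial over $X/\ZZ_2$, so its first Chern class $Nx$ vanishes in cobordism. Proposition \ref{prop:local} gives $h_v(X)\le v(Nx)$.
\end{proof}

\begin{lem}\label{lem:lens}
For every $n$ and every $\eta\in(0,2)$ there is a $\ZZ_2$-complex $Y$ with $\rho(Y)\ge n$ such that $h_v(Y)\le2$ whenever $v(b_1)\ge\eta$.
\end{lem}
\begin{proof}
Fix an integer $p>2/\eta$. Let $i>p$ and $s=4^{i-p}$. Let $Y$ be the quotient of $S^{2s-1}\subset\CC^s$ by the $2^i$-th roots of unity, with the involution induced by a primitive $2^{i+1}$-th root of unity. Let $\zeta$ be the tautological line bundle over the lens space $Y/\ZZ_2$, so that $L=\zeta^{2^i}$.

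We have $KU^0(Y/\ZZ_2)=\ZZ[\zeta]/(\zeta^{2^{i+1}}-1,(\zeta-1)^s)$. In the cyclotomic ring $\ZZ[\zeta]/(\zeta^{2^i}+1)$, the element $L-1=-2$ is a unit multiple of $(\zeta-1)^{2^i}$. Hence $2^n(L-1)\ne0$ in $KU^0(Y/\ZZ_2)$ if $(n+1)2^i<s$. This holds for large $i$, and then Lemma \ref{lem:K} gives $\rho(Y)\ge h_K(Y)\ge n$.

Let $z\in MUP^0(Y/\ZZ_2)$ be the Euler class of $\zeta$. Then $z^s=0$ and $x=[2^i](z)$. Put $\mathfrak b=(2,b_1)$. Modulo $\mathfrak b$ the formal group law has height at least two, so $[2](z)\in\mathfrak bz+(z^4)$. By induction on $i$ we get
$$[2^i](z)\in\sum_{j=0}^i\mathfrak b^j\,z^{4^{i-j}}.$$
The terms with $j<p$ vanish in $MUP^0(Y/\ZZ_2)$. Thus $x\in\mathfrak b^pz$ in this ring.

Suppose that $v(b_1)\ge\eta$, and let $A$ be a valuation algebra for $O_v$. Since $v(g)=\infty$, we have $v(2)=2+v(y)\ge\eta$. So the image of $\mathfrak b^p$ in $\Lambda_0$ lies in $\xi\Lambda_0$. In the ring $\pi_0F(Y_+,A^\flat)^h$ we therefore have $\xi=\xi zc$ for some $c$. The element $z$ is central and nilpotent, so $\xi$ vanishes on $Y$. Hence $h_v(Y)\le v(\xi)=2$.
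\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Put $q=\lceil\log_2n\rceil$. The lower bound is trivial for $q=1$. Let $q\ge2$ and $\rho(X),\rho(Y)\ge n>2^{q-1}$. Lemma \ref{lem:K} with $m=q-2$ shows that the integers $h_K(X)$ and $h_K(Y)$ are at least $2q-2$. Hence
$$\rho(X\times Y)\ge h_K(X\times Y)\ge2q-2.$$

For the upper bound, put $m=q-1$ and $X=U(2^m)$, and take $Y$ as in Lemma \ref{lem:lens}. Then $\rho(X),\rho(Y)\ge n$. Let $v\in\VV$. If $v(b_1)\ge\eta$, then $h_v(Y)\le2$. Otherwise $v(y)=v(b_1)<\eta$, because $y\equiv b_1$ modulo $x$. In that case $v(2)<2+\eta$, and Lemma \ref{lem:U} gives $h_v(X)\le2q+m\eta$. By Corollary \ref{cor:rho} we have $\rho(X\times Y)\le2q+m\eta$. Since $\eta$ is arbitrarily small, the theorem follows.
\end{proof}

\begin{rem}\label{rem:fail}
There is a $\ZZ_2$-map $X^{*k}\times Y^{*k}\to(X\times Y)^{*(2k-1)}$. Indeed, given a point $(\sum s_ip_i,\sum t_jq_j)$, let $\lambda_{ij}$ be the barycentric coordinates of $(s,t)$ in the staircase triangulation of $\Delta^{k-1}\times\Delta^{k-1}$. For each pair with $\lambda_{ij}>0$, place $\lambda_{ij}(p_i,q_j)$ in the factor numbered $i+j-1$.

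By Theorem \ref{thm:log} we can take $\rho(X),\rho(Y)\ge32$ and $\rho(X\times Y)<11$. Then $X^{*k}$ and $Y^{*k}$ have index at least $32k-1$, while their product has index at most $22k$ for large $k$. So these pairs violate \eqref{eq:top}, as asked for in Problem 1.3 of \cite{Matsushita}.
\end{rem}

\end{document}
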